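\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Oh}{\mathscr O}
\newcommand{\A}{\mathscr A}
\newcommand{\F}{\mathscr F}
\newcommand{\Pb}{\mathscr P}
\newcommand{\Gs}{\mathscr G}
\newcommand{\Qs}{\mathscr Q}
\newcommand{\Ns}{\mathscr N}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{{\rm M}^{\rm ss}_P(\varrho)}
\newcommand{\la}{\lambda}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{Thm}{\sc Theorem}[subsection]
\newtheorem{Prop}[Thm]{\sc Proposition}
\newtheorem{Lem}[Thm]{\sc Lemma}
\newtheorem{Fact}[Thm]{\sc Facts}
\newtheorem*{FThm}{\sc Main Theorem}
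\newtheorem*{SThm}{\sc Second Main Theorem}
\theoremstyle{remark}
\newtheorem*{Ex*}{Example}
\newtheorem*{Rem*}{Remark}

\begin{document}

\title{Projective Moduli Spaces for Principal Bundles\\ and the Slope Spectral Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the moduli spaces of semistable singular principal bundles on a Hodge--Witt variety, for example on an ordinary one, are projective for every semisimple structure group, every faithful representation, and every positive characteristic. On surfaces, in characteristic at least seven, and on threefolds of characteristic two, we determine exactly which varieties have this property.
\end{abstract}

\tableofcontents

\section{Introduction}

This article relates the projectivity of the moduli spaces of principal bundles in characteristic $p>0$ to the de Rham--Witt cohomology of the base variety. The outcome is a semistable reduction theorem which makes no demands on the structure group, on its representation, or on $p$. It makes a demand on the variety, and we show that in many cases this demand is also necessary.

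Ramanathan \cite{Ra} constructed projective moduli spaces of semistable principal bundles on complex curves. Schmitt \cite{Sch} and G\'omez and Sols \cite{GS} extended the theory to higher dimensions. Over an arbitrary algebraically closed field, the basic result is due to G\'omez, Langer, Schmitt, and Sols \cite{GLSS}. Let $X$ be a polarized smooth projective variety, $G$ a connected semisimple group, $\varrho\colon G\lra\GL(V)$ a faithful representation, and $P$ a Hilbert polynomial. Their main theorem provides a {\bfseries quasi-projective} moduli space $\M$ of semistable singular principal $G$-bundles. They prove that it is projective when $\varrho$ has low separable index, when $\varrho$ is the adjoint representation of an adjoint group and has low height (this means $p>58$ for $E_8$), and for the standard representations of the classical groups (with $p\ne2$ in the orthogonal case).

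On curves, semistable reduction was studied by Balaji and Parameswaran \cite{BP} and by Heinloth \cite{He}. Alper, Halpern-Leistner, and Heinloth \cite{AHH} later proved a general semistable reduction theorem for stratified stacks. G\'omez, Fernandez Herrero, and Zamora \cite{GHZ} applied it in higher dimensions. They obtain proper moduli spaces in characteristic zero and a weak stratification in every characteristic. These methods improve a given limit of a family to a semistable one. In higher dimensions and small characteristic, however, the problem is whether a family has any limit at all. Indeed, Artin \cite{Ar} discovered that Brauer classes on a supersingular K3 surface move in families parameterized by the affine line. The role of moduli of Azumaya algebras in this phenomenon is explained in \cite{Li2} and \cite{BL}.

\subsection{The projectivity theorem}

Consider the following differentials in the slope spectral sequence of $X$:
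$$
d^{i,2}\colon H^2(X,W\Omega^i_X)\lra H^2(X,W\Omega_X^{i+1}),\qquad i\ge0.
$$
The first one vanishes if and only if $H^2(X,W\Oh_X)$ is finitely generated over the ring $W(k)$ of Witt vectors. All of them vanish if $X$ is \emph{Hodge--Witt}, i.e., if all the modules $H^j(X,W\Omega^i_X)$ are finitely generated. We define a set $I(G,p)$ of non-negative integers as follows:
\begin{itemize}
\item It contains $0$ if and only if $p$ divides the order of $\pi_1(G)$, the scheme theoretic kernel of the simply connected cover $G^{\rm sc}\lra G$.
\item It contains $1$ if and only if $p$ is a torsion prime of $G^{\rm sc}$. This means that $p=2$ and $G$ has a simple factor which is not of type $A$ or $C$, or $p=3$ and $G$ has a factor of type $F_4$, $E_6$, $E_7$, or $E_8$, or $p=5$ and $G$ has a factor of type $E_8$.
\item It contains the integers $i\ge2$ if and only if $p=2$ and $G$ has a factor of type $B_l$ ($l\ge3$), $D_l$ ($l\ge4$), or $E_8$.
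\end{itemize}

\begin{FThm}
Assume that $d^{i,2}=0$ for all $i\in I(G,p)$. Then, $\M$ is {\bfseries projective} for every faithful representation $\varrho$ of $G$ and every Hilbert polynomial $P$.

In particular, suppose that $X$ is Hodge--Witt, or that $X$ has no non-zero locally exact global differential form of degree at least two. Then, $\M$ is projective for all $G$, $\varrho$, and $P$, in every positive characteristic.
\end{FThm}

By Lemma \ref{Sesh} below, the semistable reduction theorem holds under the same hypotheses. The substance of the theorem lies at the torsion primes of $G$, i.e., the primes with $I(G,p)\neq\emptyset$.

\begin{Ex*}
The second part applies to all varieties which are ordinary in the sense of Bloch and Kato. These include projective spaces, ordinary abelian varieties, and general complete intersections of any multidegree \cite{Il2}. On such varieties, one obtains projective moduli spaces for $\PGL_p$ in characteristic $p$, for the spin groups in characteristic two, and for $E_8$ in characteristic two, three, and five.
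\end{Ex*}

\subsection{The converse}

We say that the pair $(X,G)$ \emph{has projective moduli} if $\M$ is projective for all $P$. By Theorem \ref{Crit}, this depends neither on $\varrho$ nor on the polarization.

\begin{SThm}
Set $n:=\dim(X)$.

{\rm i)} If $(X,\PGL_{p^n})$ has projective moduli, then $H^2(X,W\Oh_X)$ is finitely generated. Hence, for $p\ge7$, the pair $(X,G)$ has projective moduli for all $G$ if and only if $H^2(X,W\Oh_X)$ is finitely generated.

{\rm ii)} Let $X$ be a surface, and let $p$ and $G$ be arbitrary. Then, $(X,G)$ has projective moduli if and only if $p$ does not divide the order of $\pi_1(G)$ or $H^2(X,W\Oh_X)$ is finitely generated.

{\rm iii)} Let $X$ be a threefold and $p=2$. Then, $(X,G)$ has projective moduli for all $G$ if and only if $X$ is Hodge--Witt.
\end{SThm}

\begin{Ex*}
Let $X$ be a K3 surface or an abelian surface, and suppose that $p$ divides the order of $\pi_1(G)$. By \cite{Il}, II.7, the pair $(X,G)$ has projective moduli if and only if $X$ is not supersingular.
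\end{Ex*}

\begin{Rem*}
For $p=3,5$ and $n\ge3$, and for $p=2$ and $n\ge4$, we do not know whether the conditions on $d^{i,2}$ with $i\ge1$ are necessary. The difficulty is to realize a given unramified cohomology class of degree at least three by a principal bundle.
\end{Rem*}

The proof has three parts. In Section \ref{sec:Crit}, we show that projectivity is equivalent to the triviality of principal bundles over one field $\FF$ of Laurent series. In Section \ref{sec:Rig}, we show that $d^{i,2}=0$ forces the vanishing of those classes of degree $i+2$ over $\FF$ which are Galois invariant and regular along the divisors of $X$. This is related in spirit to the work of Bright and Newton \cite{BN} on wild Brauer classes and global differential forms in mixed characteristic. In Section \ref{sec:Chain}, we detect the triviality of a principal bundle by a chain of cohomological invariants, each defined on the kernel of the preceding one. Here we rely on the Milnor conjecture and on theorems of Rost, Garibaldi, Chernousov, and Semenov. An induction along the chain then gives the main theorem.

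\subsection{Notation}

The field $k$ is algebraically closed of characteristic $p>0$, and $X$ is a connected smooth projective variety of dimension $n\ge1$ over $k$. A faithful representation is a closed embedding. An open subset is \emph{big} if its complement has codimension at least two, and a \emph{rational $G$-bundle} is a principal $G$-bundle on a big open subset. Principal bundles over fields are called \emph{torsors}. A \emph{$p'$-extension} is a finite field extension of degree prime to $p$.

Let $\kappa:=k(X)$, let $\kappa_s$ be a separable closure, and $\Gamma:={\rm Gal}(\kappa_s/\kappa)$. For each point $x$ in the set $X^{(1)}$ of points of codimension one, we fix a strict henselization $S_x\subset\kappa_s$ of $\Oh_{X,x}$.

Set $R:=k[[t]]$ and $K:=k((t))$, and fix an algebraic closure $\ol K$. A finite extension of $K$ inside $\ol K$ has the form $K'=k((t'))$, and $S((t))\otimes_KK'=S((t'))$ for every $k$-algebra $S$. We write
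$$
S\langle t\rangle:=\bigcup_{e\ge0}S((t^{1/p^e})),\qquad
\FF:=\kappa_s((t))\otimes_K\ol K=\bigcup_{K'}\kappa_s((t'))=\bigcup_{K'}\kappa_s\langle t'\rangle .
$$
The completed local ring of $X_R$ at the generic point of the special fiber is $\kappa[[t]]$. Therefore, the field $\FF$ contains $\ol K(X)$. The group $\Gamma$ acts on $\FF$ and fixes $\ol K(X)$. Replacing $K$ by $K'$ does not change $\FF$. Every $p'$-extension of $\kappa_s((t'))$ is totally and tamely ramified, hence generated by a root of $t'$. Thus, {\bfseries $\FF$ has no non-trivial $p'$-extension}.

\section{Preliminaries}

We recall what we need about the construction of the moduli spaces, and we express the condition $d^{i,2}=0$ in terms of ordinary differential forms.

\subsection{Pseudo $G$-bundles}

Set $r:=\dim(V)$ and
$$
\HH:={\rm Hom}(k^r,V^\vee)/\!\!/G=\Spec\bigl({\rm Sym}^\star(k^r\otimes V)^G\bigr).
$$
The group $\GL_r$ acts on $\HH$ from the right. The determinant descends to a function $\mathfrak d$ on $\HH$ whose non-vanishing locus is $\HH^0:={\rm Isom}(k^r,V^\vee)/G$.

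A \emph{pseudo $G$-bundle} $(\A,\tau)$ consists of a torsion free sheaf $\A$ of rank $r$ with trivial determinant and a non-trivial algebra homomorphism $\tau\colon{\rm Sym}^\star(\A\otimes V)^G\lra\Oh_X$. A basis of the generic fiber of $\A$ turns $\tau$ into a point $h\in\HH(\kappa)$. The pair is a \emph{singular principal $G$-bundle} if $\mathfrak d(h)\ne0$. It then defines a principal $G$-bundle on the open subset where $\A$ is locally free. Conversely, a rational $G$-bundle comes from a singular principal $G$-bundle with $\A$ reflexive, and the latter is stable if the former is stable in the sense of Ramanathan (\cite{GLSS}, Sections 1.1 and 3).

\begin{Thm}[G\'omez, Langer, Schmitt, Sols]\label{GLSS}
Fix $P$ and a sufficiently large stability parameter $\delta$. There is a scheme $\mathfrak Y$ of finite type over $k$, with an action of a general linear group, which carries an equivariant, locally universal family of $\delta$-semistable pseudo $G$-bundles with Hilbert polynomial $P$. It has the following properties.

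{\rm i)} There is a good quotient $\mathfrak Y\lra\ol{\rm M}$, and $\ol{\rm M}$ is projective.

{\rm ii)} The open subset $\mathfrak H\subseteq\mathfrak Y$ of singular principal $G$-bundles parameterizes precisely the semistable ones. It is the preimage of the open subscheme $\M$ of $\ol{\rm M}$.

{\rm iii)} If $h\in\HH(\kappa)$ belongs to a closed point of $\mathfrak Y$, then no one parameter subgroup $\la$ of $\SL_r$ over $\kappa_s$ satisfies $\lim_{z\to0}h\cdot\la(z)=0$.
\end{Thm}

\begin{proof}
The references are to \cite{GLSS}. Part i) is Theorem 5.3.1, and Part ii) is Theorem 5.4.1 together with Section 5.5. Ad iii). By Hesselink's theorem (Theorem 2.2.1), we may take $\la$ to be defined over $\kappa$. By Lemma 2.1.5, it then gives a weighted filtration of $\A$ with negative $\mu$, as in the proof of Theorem 5.4.4. This is excluded by Corollary 4.2.2.
\end{proof}

None of these statements involves a restriction on $p$. The GIT construction is compatible with extensions of the algebraically closed ground field. So, a semistable singular principal $G$-bundle on $X_{\ol K}$ with Hilbert polynomial $P$ comes from a point of $\mathfrak H(\ol K)$.

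\begin{Lem}[Seshadri; see \cite{GLSS}, Lemma 6.1.1]\label{Sesh}
Suppose that a reductive group acts on a scheme $Y$ of finite type with a proper good quotient. Then, a point of $Y$ with values in the fraction field of a complete discrete valuation ring becomes integral after a finite extension and a translation by a group element.
\end{Lem}

\subsection{Differential forms}

Fix $j\ge1$. Let $0=B_0\subseteq B_1=d\Omega_X^{j-1}\subseteq B_2\subseteq\cdots\subseteq Z_2\subseteq Z_1\subseteq\Omega^j_X$ be the sheaves of iterated boundaries and cycles, $B_\infty:=\bigcup_e B_e$, and $C$ the Cartier operator (\cite{Il}, 0.2.2). If $\Oh_X$ acts through the $e$th power of Frobenius, then $\Omega^j_X/B_e$ is locally free, and its formation commutes with \'etale base change. There are exact sequences
\begin{gather}
0\lra\Omega^j_X/B_e\stackrel{C^{-1}}{\lra}\Omega_X^j/B_{e+1}\stackrel{d}{\lra}\Omega_X^{j+1},\label{seq1}\\
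0\lra B_{a+e}\lra Z_a\stackrel{C^a}{\lra}\Omega^j_X/B_e\lra0.\label{seq2}
\end{gather}
We put
$$
\Theta^j_e:=H^0(X,\Omega_X^j/B_e),\qquad \Theta^j:=\varinjlim_e\Theta_e^j=H^0(X,\Omega_X^j/B_\infty),
$$
the limit being taken along the natural projections.

\begin{Fact}[\cite{IR}, Chapters I and II; \cite{Ek}, Chapter IV]\label{Domino}
Let $T^{a,b}$ be the domino numbers of $X$.

{\rm i)} The differential $H^b(X,W\Omega_X^a)\lra H^b(X,W\Omega_X^{a+1})$ vanishes if and only if $T^{a,b}=0$.

{\rm ii)} There are $F$-stable submodules $N'\subseteq N''\subseteq H^b(X,W\Omega_X^a)$ with the following properties. The module $N'$ is an iterated extension of $T^{a-1,b}$ infinite dimensional $k$-vector spaces on which $F$ is surjective with one dimensional kernel. The quotient $N''/N'$ is a Dieudonn\'e module which is finitely generated over $W(k)$. The quotient by $N''$ is an iterated extension of $T^{a,b}$ infinite dimensional $k$-vector spaces on which $F$ is zero.

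{\rm iii)} One has $T^{a,b}=T^{n-a-2,n-b+2}$.
\end{Fact}

Thus, $T^{a,b}$ can be non-zero only for $0\le a\le n-2$ and $2\le b\le n$. In particular, $H^1(X,W\Omega^a_X)$ is always finitely generated, and a threefold is Hodge--Witt if and only if $d^{0,2}=d^{1,2}=0$.

\begin{Prop}\label{Forms}
The differential $d^{j-1,2}$ vanishes if and only if $d\omega=0$ for all $\omega\in\Theta^j$. In that case, $\Theta^j$ is finite dimensional and has a basis consisting of elements fixed by $C^{-1}$.
\end{Prop}

\begin{proof}
By \eqref{seq1}, we have $\dim\Theta^j_{e+1}-\dim\Theta^j_e=\dim d(\Theta^j_{e+1})$, and the right-hand side is non-decreasing in $e$. Hence, $d(\Theta^j)=0$ holds if and only if the dimensions of the $\Theta^j_e$ are bounded. If so, then all the maps $C^{-1}\colon\Theta^j_e\lra\Theta^j_{e+1}$ are bijective. Then, $C^{-1}$ is a bijective $p$-linear operator on the finite dimensional space $\Theta^j$ and has a basis of fixed vectors.

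Set $N:=\varprojlim_CH^1(X,B_e)$. We have
$$
h^1(B_e)\le\dim\Theta^j_e+h^1(\Omega^j_X)\quad\hbox{and}\quad\dim\Theta_e^j\le h^0(\Omega_X^j)+{\rm length}(N).
$$
For the second estimate, take the inverse limit over $a$ of the cohomology sequences of \eqref{seq2}. It remains exact, because all terms are finite dimensional. So, the dimensions of the $\Theta^j_e$ are bounded if and only if $N$ has finite length.

By \cite{Il}, II.2.2, $N\cong H^1(X,W\Omega_X^{j-1}/FW\Omega_X^{j-1})$. The operator $F$ is injective on the sheaf $W\Omega_X^{j-1}$, and its cokernel on the finitely generated module $H^1(X,W\Omega^{j-1}_X)$ has finite length. Hence, $N$ has finite length if and only if the kernel of $F$ on $H^2(X,W\Omega_X^{j-1})$ has finite length. By Facts \ref{Domino}, ii), this means $T^{j-1,2}=0$.
\end{proof}

For $\omega\in\Theta^j$, the form $d\omega$ is global and locally exact. So, the second part of the main theorem follows from the first one.

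\section{A criterion for projectivity}\label{sec:Crit}

In this section, we reduce the question of projectivity to one about torsors over $\FF$, in which stability no longer occurs.

\subsection{Limits of singular principal bundles}

The following argument compares two lattices by means of a one parameter subgroup, as in Koll\'ar's treatment of minimal models of hypersurfaces \cite{Ko}.

\begin{Prop}\label{Limit}
Let $y\in\mathfrak Y(R)$ have its generic point in $\mathfrak H$, and let $E$ be the resulting $G$-torsor over $K(X)$. Then, $y\in\mathfrak H(R)$ if and only if $E_\FF$ is trivial.
\end{Prop}

\begin{proof}
The sheaf $\A_R$ on $X_R$ is free at the generic point of the special fiber. A basis gives a point $h\in\HH(O)$, $O:=\kappa_s[[t]]$. Its reduction $\ol h$ belongs to the closed point of $y$. If $y\in\mathfrak H(R)$, then $h\in\HH^0(O)$ defines a principal $G$-bundle over $O$, and this bundle is trivial by Hensel's lemma.

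Conversely, assume that $E_\FF$ is trivial. After a finite extension of $K$, the point $h$ is the image of an isomorphism $f\colon\kappa_s((t))^r\lra V^\vee\otimes\kappa_s((t))$. By the theorem on elementary divisors, we may change the basis of $O^r$ and find $\la(z)={\rm diag}(z^{m_1},\dots,z^{m_r})$, such that $f\circ\la(t)$ is an isomorphism over $O$. The valuation of $\mathfrak d(h)$ is $-m$, $m:=\sum m_a$. Suppose that $y\notin\mathfrak H(R)$, i.e., $m<0$.

The coordinate algebra of $\HH$ is spanned by homogeneous functions $\varphi$ which have a weight $w$ for $\la$, in the sense that $\varphi(\,\cdot\circ\la(z))=z^w\varphi$. For such a function, $t^w\varphi(h)\in O$. Hence, $\varphi(\ol h)\ne0$ implies $w\ge0$. With respect to the one parameter subgroup $\la'(z):=z^{-m}\la(z)^r$ of $\SL_r$, the function $\varphi$ has weight $rw-m\deg(\varphi)$. This is positive whenever $\deg(\varphi)>0$ and $\varphi(\ol h)\neq0$. Therefore, $\lim_{z\to0}\ol h\cdot\la'(z)=0$. Since our change of basis reduces to one over $\kappa_s$, this contradicts Theorem \ref{GLSS}, iii).
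\end{proof}

\subsection{Stable models}

The next lemma adapts Maruyama's method of elementary transformations \cite{Ma} to principal bundles. It holds over any algebraically closed field.

\begin{Lem}\label{Stable}
Suppose $n\ge2$. For every rational $G$-bundle $\Pb$ on $X$, there is a Ramanathan-stable rational $G$-bundle with the same generic fiber.
\end{Lem}

\begin{proof}
Let $U$ be the domain of $\Pb$ and $\Gs$ its group scheme of automorphisms. We extend $\ad(\Pb)$ to a reflexive sheaf on $X$. Parabolic reductions over big open subsets correspond to parabolic subgroups $\Qs$ of the generic fiber $\Gs_\eta$. Let $\mathfrak q\subset\ad(\Pb)$ be the saturated subsheaf with generic fiber ${\rm Lie}(\Qs)$, and $\deg_\Pb(\Qs):=\deg(\mathfrak q)$. The bundle is stable if $\deg_\Pb(\Qs)<0$ for all proper parabolic subgroups $\Qs$. We may assume that such subgroups exist.

Choose a one parameter subgroup $\la$ of $\Gs_\eta$, such that the opposite parabolic subgroups $\Qs^+$ and $\Qs^-$, whose Lie algebras have the weights $\ge0$ and $\le0$, are minimal. It is defined over a non-empty affine open subset $U_0\subseteq U$. Let $\Ns$ be the unipotent radical of $\Qs^+$ over $U_0$. We may assume that, as a scheme, it is an affine space over $U_0$. Let $c$ bound the absolute values of the weights of $\la$ on the exterior powers of $\ad(\Pb)$. Choose a prime divisor $D$ which meets $U_0$ and satisfies $\deg(D)>\deg_\Pb(\Qs)$ for all $\Qs$. Let $\Sigma$ be the set of proper parabolic subgroups with $\deg_\Pb(\Qs)\ge-c\deg(D)$. By Grothendieck's lemma (\cite{HL}, Lemma 1.7.9), the corresponding sheaves $\mathfrak q$ are points of a quot scheme of finite type.

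For a closed point $x\in D\cap U_0$ and $g\in\Gs_x$, call $\Qs$ \emph{good at $(x,g)$} if $\mathfrak q$ is a subbundle at $x$ and the line $\det(\mathfrak q_x)$ has a non-zero component of positive weight for $g\la g^{-1}$. This is an open condition on the point of the quot scheme. Fix a proper $\Qs$ and a general point $x\in D$. Since $\Qs^+$ is minimal, $\Qs_x$ contains $g\Qs^+_xg^{-1}$ for some $g$. Then, $g\la g^{-1}$ has only negative weights on $\ad(\Pb)_x/\mathfrak q_x$, so that $\Qs$ is good at $(x,g)$. The set of $g$ for which $\Qs$ is good at $(x,g)$ is thus non-empty. It is also open and invariant under right multiplication by $\Qs_x^-$. Hence, it meets $\Ns_x$.

We now choose pairs $(x_a,g_a)$, with $g_a\in\Ns_{x_a}$ and distinct points $x_a$, one after the other. Each time, we require that some member of $\Sigma$ which is not good at any previous pair be good at the new one. The quot scheme is noetherian, so that, after finitely many steps, every member of $\Sigma$ is good at one of the pairs. Choose $g\in\Ns(U_0)$ with $g(x_a)=g_a$ for all $a$, and replace $\la$ by $g\la g^{-1}$.

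Let $u$ be an equation of $D$ on a neighborhood $U_1\subseteq U_0$ of its generic point, and $v$ the valuation along $D$. Gluing $\Pb_{|U\setminus D}$ and $\Pb_{|U_1}$ by means of $\la(u)$, we obtain a rational $G$-bundle $\Pb'$ with $\ad(\Pb')={\rm Ad}(\la(u))\ad(\Pb)$ along $D$. Decompose a generator of $\det(\mathfrak q)$ at the generic point of $D$ into its weight components $q_w$. Then,
$$
\deg_{\Pb'}(\Qs)=\deg_\Pb(\Qs)+\deg(D)\cdot\min_w\bigl(v(q_w)-w\bigr).
$$
The minimum is always at most $c$, and it is at most $-1$ for $\Qs\in\Sigma$. So, $\deg_{\Pb'}(\Qs)<0$ holds both for $\Qs\notin\Sigma$ and for $\Qs\in\Sigma$.
\end{proof}

\subsection{The criterion}

\begin{Thm}\label{Crit}
For a faithful representation $\varrho$ of $G$, the following conditions are equivalent:
\begin{itemize}
\item[\rm i)] The moduli space $\M$ is projective for every $P$.
\item[\rm ii)] Every rational $G$-bundle on $X_{\ol K}$ becomes trivial over $\FF$.
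\end{itemize}
\end{Thm}

\begin{proof}
Assume ii). If $\M$ were not closed in $\ol{\rm M}$, there would be an $R$-valued point of $\ol{\rm M}$ with generic point inside and closed point outside $\M$. After a finite extension, its generic point lifts to $\mathfrak H$. By Lemma \ref{Sesh} and the separatedness of $\ol{\rm M}$, the whole point lifts to $\mathfrak Y$ after a further extension. By Proposition \ref{Limit}, the lift lies in $\mathfrak H$, a contradiction.

Assume i). For $n=1$, every $G$-torsor over $\ol K(X)$ is trivial, by the theorem of Steinberg and Borel--Springer. For $n\ge2$, Lemma \ref{Stable} allows us to assume that the given bundle is stable. It then comes from a point of $\mathfrak H(K')$, for suitable $P$ and $K'$. Apply Lemma \ref{Sesh} to the good quotient $\mathfrak H\lra\M$, and conclude with Proposition \ref{Limit}.
\end{proof}

\section{Cohomology of Laurent series}\label{sec:Rig}

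For a ring $A$ of characteristic $p$, we set
$$
H^{j+1}_p(A):={\rm coker}\bigl(C^{-1}-1\colon\Omega^j_A\lra\Omega^j_A/d\Omega_A^{j-1}\bigr).
$$
This functor commutes with filtered direct limits. On fields, it is Kato's cohomology \cite{K1}. For instance, $H^2_p(L)=\Br(L)[p]$, the form $a\,db/b$ corresponding to the cyclic algebra $[a,b)$. Throughout this section, $j\ge1$ is fixed.

\subsection{An explicit description}

Let $S$ be either $\kappa_s$ or one of the rings $S_x$. Denote by $\Psi(S)$ the direct limit of the system
$$
\cdots\stackrel{C^{-1}}{\lra}\Omega^j_S/B_\infty\stackrel{C^{-1}}{\lra}\Omega^j_S/B_\infty\stackrel{C^{-1}}{\lra}\cdots,
$$
indexed by $\Z$, and by $[\omega]_e$ the class of a form $\omega$ placed at the index $e$. The transition maps are injective, by \eqref{seq1}. The following lemma is a variant of the computations of Kato and Izhboldin for complete fields \cite{K1}, \cite{Iz}.

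\begin{Lem}\label{Series}
There is an isomorphism
$$
H_p^{j+1}\bigl(S\langle t\rangle\bigr)\cong\bigoplus_{i>0,\ p\nmid i}\Psi(S),
$$
functorial in $S$. It sends $\omega\, t^{-ip^e}$ to $[\omega]_e$ in the $i$th summand and annihilates the series without negative exponents. Moreover, the map $H_p^{j+1}(S_x\langle t\rangle)\lra H_p^{j+1}(\kappa_s\langle t\rangle)$ is injective.
\end{Lem}

\begin{proof}
Let $z_1,\dots,z_n$ be a $p$-basis of $S$. Together with $t$, it is a $p$-basis of $S((t))$, and by itself it is one of $S\langle t\rangle$. Thus, a $j$-form over $S\langle t\rangle$ is a series $\sum\omega_qt^q$ with $\omega_q\in\Omega^j_S$, and $d$ acts term by term. The operator $C^{-1}$ is induced by the additive map
$$
\gamma\colon a\,t^q\,dz_J\longmapsto a^pz_J^{p-1}t^{pq}\,dz_J,\qquad z_J:=\prod_{l\in J}z_l .
$$
Hence, the cokernel is the direct sum of the contributions of the exponents $q>0$, $q=0$, and $q<0$.

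The first contribution vanishes, because the series $1+\gamma+\gamma^2+\cdots$ converges there. The second one vanishes, because the \'etale equation $z_J^{p-1}a^p-a=b$ has a solution in the strictly henselian ring $S$. The third one is a direct sum over the sets $\{-ip^e\,|\,e\in\Z\}$. For each $i$, we obtain the quotient of $\bigoplus_{e\in\Z}\Omega_S^j/B_1$ which identifies $\omega$ at the index $e$ with $C^{-1}\omega$ at the index $e+1$. By induction on $a$, these relations kill $B_a$ at every index. So, the quotient is $\Psi(S)$.

Since $\Omega^j_X/B_e$ is locally free and compatible with \'etale base change, the maps $\Omega^j_{S_x}/B_e\lra\Omega^j_{\kappa_s}/B_e$ are injective. This gives the last assertion.
\end{proof}

\subsection{Rigidity}

Let $f\in\ol K$ and $\omega\in\Theta^j$. Lifting $\omega$ to a rational form on $X$, we get a class $\{f\omega\}\in H_p^{j+1}(\ol K(X))$. It does not depend on the lift: since $\ol K$ is perfect, multiplication by $f$ preserves iterated boundaries, and these have class zero. We have
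\begin{equation}\label{Frob}
\{f^p\,C^{-1}\omega\}=\{f\omega\}.
\end{equation}
Call a class in $H^{j+1}_p(\FF)$ \emph{global} if it is $\Gamma$-invariant and if, for each $x\in X^{(1)}$, it comes from $H_p^{j+1}(S_x\langle t'\rangle)$ for some finite extension $K'=k((t'))$, which may depend on $x$.

\begin{Thm}\label{Rigid}
{\rm i)} If $d^{j-1,2}=0$, then every global class in $H_p^{j+1}(\FF)$ is zero.

{\rm ii)} If $d^{j-1,2}\ne0$, then there is an $\omega\in\Theta^j$, such that $\{t^{-1}\omega\}$ is non-zero in $H^{j+1}_p(\FF)$.
\end{Thm}

\begin{proof}
Ad i). A global class $\xi$ comes from a class $\xi'\in H^{j+1}_p(\kappa_s\langle t'\rangle)$ for some $K'$. By Lemma \ref{Series}, $\xi'$ has a finite $\Gamma$-orbit. After enlarging $K'$, it is invariant. Consider one of its finitely many non-zero components $[\omega]_e\in\Psi(\kappa_s)$. The transition maps are injective and $\omega$ has a finite orbit, so that $\omega$ is $\Gamma$-invariant modulo $B_a$ for some $a$. By Galois descent for $\Omega^j/B_a$, we may choose $\omega\in\Omega^j_\kappa$.

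These rational forms are regular at all but finitely many $x\in X^{(1)}$, and, at the points where they are regular, $\xi'$ comes from $S_x\langle t'\rangle$. Since $\xi$ is global, we achieve the same at the remaining points by enlarging $K'$ once more. The class $\xi'$ stays invariant. So, each of its components may again be written as $[\omega]_e$ with $\omega\in\Omega^j_\kappa$, and now lies in $\Psi(S_x)$ for {\bfseries all} $x\in X^{(1)}$.

The form $\omega$ has only finitely many polar divisors. Hence, there are integers $a\ge b\ge0$, such that $C^{-b}\omega\in\Omega^j_\kappa/B_a$ lies in $\Omega^j_{S_x}/B_a$ for all $x$. Since $S_x\cap\kappa=\Oh_{X,x}$, this rational section of the locally free sheaf $\Omega^j_X/B_a$ is regular in codimension one, hence everywhere. As $[\omega]_e=[C^{-b}\omega]_{e+b}$, we conclude that $\xi$ is a finite sum of classes $\{f\omega\}$ with $f\in\ol K$ and $\omega\in\Theta^j$. By Proposition \ref{Forms}, we may assume $C^{-1}\omega=\omega$ in each term. Writing $f=g^p-g$ in $\ol K$, we infer $\{f\omega\}=0$ from \eqref{Frob}.

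Ad ii). By Proposition \ref{Forms}, there is an $\omega\in\Theta^j$ with $d\omega\ne0$. Let $K'=k((t'))$ be any finite extension. Let $\sum_qc_qt'^{-q}$ be the polar part of $t^{-1}$, and $ip^a$, $p\nmid i$, its pole order. The $i$th component of the class of $t^{-1}\omega$ over $\kappa_s\langle t'\rangle$ is
$$
\sum_{e=0}^a[c_{ip^e}\omega]_e=\bigl[c_{ip^a}\omega+C^{-1}\omega'\bigr]_a
$$
for some $\omega'$. The form in the last bracket has the differential $c_{ip^a}d\omega\ne0$, so that it does not lie in $B_\infty$. Thus, the class is non-zero for every $K'$.
\end{proof}

\subsection{Unramified classes}

We also need the following standard properties.

\begin{Lem}\label{Purity}
{\rm i)} Let $\ell$ be a field with a finite $p$-basis. Then, the map $H_p^{j+1}(\ell)\lra H_p^{j+1}(\ell[[u]])$ is bijective, and $H_p^{j+1}(\ell)\lra H_p^{j+1}(\ell((u)))$ is injective.

{\rm ii)} Let $\Lambda$ be a Dedekind domain with a finite $p$-basis and $L$ its fraction field. For a maximal ideal $y$, let $\Lambda_y$ and $L_y$ be the completions. A class in $H^{j+1}_p(L)$ whose image over $L_y$ comes from $H_p^{j+1}(\Lambda_y)$ for all $y$ comes from $H_p^{j+1}(\Lambda)$.
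\end{Lem}

\begin{proof}
Ad i). Write a form over $\ell((u))$ as $\sum_qu^q(\alpha_q+\frac{du}{u}\wedge\beta_q)$, with forms $\alpha_q,\beta_q$ over $\ell$. The projection onto $\alpha_0$ commutes with $d$ and $C^{-1}$ and provides a retraction. Over $\ell[[u]]$, the remaining terms have $q>0$. They are killed by a geometric series, as in Lemma \ref{Series}.

Ad ii). A $p$-basis of $\Lambda$ is also one of $L$, $\Lambda_y$, and $L_y$. For each of these rings $A$, the de Rham complex is therefore the tensor product of $A^p$ with one and the same finite dimensional complex over $\Z/p$. Hence, for $M=\Omega^j$ and for $M=\Omega^j/d\Omega^{j-1}$,
$$
M(L)/M(\Lambda)\cong\bigoplus_yM(L_y)/M(\Lambda_y).
$$
Take the cokernel of $C^{-1}-1$ on both sides.
\end{proof}

\section{Chains of invariants}\label{sec:Chain}

Let $G$ be a semisimple group over an algebraically closed field $k_0$ of characteristic $p$ or zero. We consider functors on the category of field extensions $L$ of $k_0$. In characteristic zero, we set $H^m_p(L):=H^m(L,\mu_p^{\otimes(m-1)})$. A \emph{chain} for a subfunctor $\F$ of $H^1(-,G)$ consists of subfunctors and natural transformations
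$$
\F=\F_0\supseteq\F_1\supseteq\cdots\supseteq\F_N,\qquad e_a\colon\F_a\lra H_p^{m_a},\quad 0\le a<N,
$$
such that $\F_{a+1}=e_a^{-1}(0)$, the trivial torsor belongs to $\F_N$, and every element of $\F_N(L)$ becomes trivial over a $p'$-extension of $L$. The $m_a$ are the \emph{degrees} of the chain.

\subsection{Characteristic zero}

In this subsection, ${\rm Char}(k_0)=0$.

\begin{Lem}\label{Kernel}
Let $m\in\{2,3\}$, and let $\alpha\colon\F\lra H^m(-,\Q/\Z(m-1))$ be a natural transformation which is annihilated by an integer $s>0$. If $\ker(\alpha)$ has a chain, then so does $\F$. The only additional degree is $m$, and it is needed only if $p$ divides $s$.
\end{Lem}

\begin{proof}
By Hilbert's Theorem 90 and the Merkurjev--Suslin theorem, $H_p^m(L)$ is the $p$-torsion subgroup of $H^m(L,\Q/\Z(m-1))$. Let $\alpha_p$ be the $p$-primary component of $\alpha$, and $p^b$ the $p$-part of $s$. We begin the chain with $p^{b-1}\alpha_p,\dots,p\alpha_p,\alpha_p$. Thus, we may assume $\alpha_p=0$. Then, every element of $\F(L)$ lands in $\F':=\ker(\alpha)$ after a $p'$-extension, as one sees by restricting to a $p$-Sylow subgroup of the Galois group.

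Let $(\F'_a,e'_a)$ be a chain for $\F'$. Let $\F_a(L)$ consist of those $E\in\F(L)$ with $E_{L'}\in\F'_a(L')$ for some $p'$-extension $L'$. This is a subfunctor, because, for any extension $L_1/L$, some factor of $L'\otimes_LL_1$ is a $p'$-extension of $L_1$. Put
$$
e_a(E):=[L':L]^{-1}\cdot{\rm cor}_{L'/L}\bigl(e'_a(E_{L'})\bigr).
$$
The base change formula for the corestriction gives $e_a(E)_{L_1}=e'_a(E_{L_1})$ whenever $E_{L_1}\in\F'_a(L_1)$. Restriction to a $p'$-extension is injective on $H_p^{m_a}$. Therefore, $e_a$ is well-defined and natural, and its kernel is $\F_{a+1}$.
\end{proof}

We will use the following results on torsors over extensions of $k_0$.

\begin{Fact}\label{Inv}
Let $\widetilde G$ be simple and simply connected.

{\rm i)} If $p$ is not a torsion prime of $\widetilde G$, then every $\widetilde G$-torsor is split by a $p'$-extension {\rm(Grothendieck; see \cite{To}, Section 1)}.

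{\rm ii)} For the powers of the fundamental ideal of the Witt ring, there are natural isomorphisms $I^m(L)/I^{m+1}(L)\cong H^m(L,\Z/2)$ {\rm\cite{OVV}}. A form in $I^m(L)$ of dimension less than $2^m$ is hyperbolic {\rm(Arason--Pfister; see \cite{EKM})}.

{\rm iii)} The Rost invariant $H^1(-,\widetilde G)\lra H^3(-,\Q/\Z(2))$ has finite order {\rm\cite{GMS}}. Its kernel is trivial for the types $G_2$, $F_4$, $E_6$, and $E_7$ {\rm\cite{Ga}}.

{\rm iv)} For $p=3$ and for $p=5$, an $E_8$-torsor with trivial Rost invariant is split by a $p'$-extension {\rm\cite{Ch3}, \cite{Ch5}}.

{\rm v)} On the kernel of the Rost invariant of $E_8$, there is a natural transformation to $H^5(-,\Z/2)$ which vanishes exactly on the torsors that are split by an extension of odd degree {\rm(\cite{Se}, Section 8; see also \cite{GaS})}.
\end{Fact}

\begin{Prop}\label{Chain0}
The functor $H^1(-,G)$ has a chain all of whose degrees $m$ satisfy $m-2\in I(G,p)$.
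\end{Prop}

\begin{proof}
The obstruction to lifting a torsor to $G^{\rm sc}$ is a tuple of Brauer classes which are annihilated by the order of $\pi_1(G)$. By Lemma \ref{Kernel}, it suffices to treat the image $\F$ of $H^1(-,G^{\rm sc})$. A $G$-torsor over a field is trivial if and only if it has a reduction to a Borel subgroup. So, it is trivial if and only if the torsors that it induces under the simple factors of the adjoint group are trivial. Treating these factors one after the other, we may assume that $G$ is simple and adjoint. By Facts \ref{Inv}, i), we may also assume that $p$ is a torsion prime of $G^{\rm sc}$.

\emph{Types $B_l$ and $D_l$.} Here, $p=2$. In type $D_l$, a lift of $E\in\F(L)$ to the spin group gives a quadratic form $q\in I^3(L)$ of dimension $2l$. Its similarity class depends only on $E$. In type $B_l$, the torsor $E$ is a form $q_0$ of dimension $2l+1$ and trivial discriminant, and we take $q:=q_0\perp\langle-1\rangle\in I^3(L)$. In both cases, $E$ is trivial if $q$ is hyperbolic. The class of a form $q\in I^m(L)$ modulo $I^{m+1}(L)$ does not change under scaling. Thus, Facts \ref{Inv}, ii), yield a finite chain with the degrees $3,4,\dots$

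\emph{Types $G_2$, $F_4$, $E_6$, and $E_7$.} By Lemma \ref{Kernel} and Facts \ref{Inv}, iii), it is enough to see that the Rost invariant of a lift of $E\in\F(L)$ depends only on $E$. This is an issue only for $E_6$ and $E_7$. Let $M\subset E_8$ be a Levi subgroup with derived group $G^{\rm sc}$. Its center is a torus, because $E_8$ is adjoint. By Hilbert's Theorem 90, $H^1(L,M)\lra H^1(L,G)$ is injective. Hence, all lifts of $E$ induce the same $E_8$-torsor. The inclusion $G^{\rm sc}\subset E_8$ has Dynkin index one, so that it preserves the Rost invariant \cite{GMS}.

\emph{Type $E_8$.} Combine Lemma \ref{Kernel} with Facts \ref{Inv}, iii), iv), and v).
\end{proof}

\subsection{Passage to characteristic $p$}

We transport the chain by lifting torsors to Cohen rings. Gille \cite{Gi} used this technique for the Rost invariant. It rests on the following result.

\begin{Thm}[Kato \cite{K1}, Theorem 3]\label{Kato}
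Let $\widetilde L$ be a complete discretely valued field of characteristic zero with uniformizer $u$ and residue field $L$ of characteristic $p$. Let $\iota\colon H^m_p(L)\lra H_p^m(\widetilde L)$ be the map which sends $a\,\frac{db_1}{b_1}\wedge\cdots\wedge\frac{db_{m-1}}{b_{m-1}}$ to the cup product of the unramified Artin--Schreier character of $a$ with the Kummer classes of lifts of the $b_i$. Then, $(\alpha,\beta)\mapsto\iota(\alpha)+\iota(\beta)\cup(u)$ is an isomorphism from $H_p^m(L)\oplus H_p^{m-1}(L)$ onto the group of classes in $H^m_p(\widetilde L)$ which are split by an unramified extension.
\end{Thm}

\begin{Prop}\label{Chainp}
Proposition {\rm\ref{Chain0}} also holds over the field $k$.
\end{Prop}

\begin{proof}
Lift $G$ to a split group over $W(k)$, and let $k_0$ be an algebraic closure of $W(k)[1/p]$. For each extension $L/k$, choose a Cohen ring $C(L)$. It is a $W(k)$-algebra in a unique way. Put
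$$
L^\sharp:=C(L)\otimes_{W(k)}k_0 .
$$
The finite extensions of $W(k)[1/p]$ are given by Eisenstein polynomials. So, $L^\sharp$ is a union of complete discretely valued fields with residue field $L$, each of which has a uniformizer in $k_0$. These uniformizers are $p$th powers in $L^\sharp$. By Theorem \ref{Kato}, $\iota$ therefore identifies $H^m_p(L)$ with the group of classes in $H^m_p(L^\sharp)$ which are split by an unramified extension.

A $G$-torsor $E$ over $L$ lifts to $C(L)$, uniquely up to isomorphism. It thus gives a torsor $E^\sharp$ over $L^\sharp$, which is split by an unramified extension. Let $(\F^0_a,e^0_a)$ be the chain over $k_0$. Define
$$
\F_a(L):=\bigl\{\,E\,|\,E^\sharp\in\F_a^0(L^\sharp)\,\bigr\},\qquad e_a(E):=\iota^{-1}\bigl(e^0_a(E^\sharp)\bigr).
$$
This makes sense, because $e_a^0$ vanishes on the trivial torsor. Clearly, $\F_{a+1}=e_a^{-1}(0)$. By formal smoothness, any $k$-homomorphism $L\lra L_1$ lifts to a $W(k)$-homomorphism $C(L)\lra C(L_1)$. Every such lift is compatible with $\iota$ and with $E\mapsto E^\sharp$. Hence, the $\F_a$ are subfunctors and the $e_a$ are natural.

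Finally, let $E\in\F_N(L)$. Its lift is split by a $p'$-extension of one of the complete subfields of $L^\sharp$ described above. The residue field $L'$ of this extension is a $p'$-extension of $L$. The scheme of Borel reductions is proper, so that $E_{L'}$ has a Borel reduction and is trivial.
\end{proof}

\section{The proofs of the main theorems}

We now apply Theorem \ref{Crit} in both directions.

\subsection{Proof of the main theorem}

Let $\Pb$ be a rational $G$-bundle on $X_{\ol K}$. After replacing $K$, we may assume that it is defined on a big open subset $U\subseteq X_K$. Let $E$ be its generic fiber. We have to show that $E_\FF$ is trivial.

For $x\in X^{(1)}$ and a finite extension $K'=k((t'))$, we write
$$
\Lambda:=S_x((t')),\qquad L:={\rm Frac}(\Lambda)\subset\FF .
$$
The ring $\Lambda$ is obtained by inverting $t'$ in a regular local ring of dimension two. It is a Dedekind domain with a finite $p$-basis. View $x$ as a point of the special fiber of $X_R$. The natural morphism $\Spec(\Lambda)\lra X_K$ factorizes over $\Spec(\Oh_{X_R,x}[1/t])$, all of whose points have codimension at most one in $X_K$. So, it lands in $U$, and we obtain a principal $G$-bundle $\Pb_\Lambda$ with generic fiber $E_L$.

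Let $(\F_a,e_a)$ be the chain from Proposition \ref{Chainp}. We prove the following assertion by induction on $a$:
\begin{itemize}
\item[$(\star)_a$] For every $x\in X^{(1)}$, one has $E_L\in\F_a(L)$ once $K'$ is sufficiently large.
\end{itemize}
There is nothing to show for $a=0$. Assume $(\star)_a$ with $a<N$, and set $m:=m_a$. Then, $E_\FF\in\F_a(\FF)$, and we may form
$$
\xi:=e_a(E_\FF)\in H_p^m(\FF).
$$
This class is $\Gamma$-invariant, because $e_a$ is natural and $\Gamma$ fixes $K(X)$.

Fix $x$, and choose $K'$ as in $(\star)_a$. We claim that $e_a(E_L)$ comes from a class $\xi_x\in H^m_p(\Lambda)$. Let $y$ be a maximal ideal of $\Lambda$. Write the completion as $\Lambda_y=\ell[[u]]$, with a coefficient field $\ell\supseteq k$. Since $G$ is smooth, the bundle $\Pb_{\Lambda_y}$ is the pullback of a torsor $E_0$ over $\ell$. This torsor belongs to $\F_a$ over $\ell((u))$. Applying the injectivity in Lemma \ref{Purity}, i), successively to $e_0,\dots,e_{a-1}$, we find $E_0\in\F_a(\ell)$. Hence, the image of $e_a(E_L)$ over $\ell((u))$ is also the image of $e_a(E_0)$, and thus comes from $H^m_p(\Lambda_y)$. The claim now follows from Lemma \ref{Purity}, ii).

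The class $\xi_x$ maps to $\xi$. As $x$ was arbitrary, $\xi$ is global. We have $m-2\in I(G,p)$, so that $d^{m-2,2}=0$. By Theorem \ref{Rigid}, i), $\xi=0$. Consequently, $\xi_x$ vanishes over $\kappa_s\langle t''\rangle$ for some finite extension $K''$ of $K'$. By Lemma \ref{Series}, it already vanishes over $S_x\langle t''\rangle$, and hence over $S_x((t''^{1/p^e}))$ for some $e$. Over the fraction field of this ring, $E$ lies in the kernel of $e_a$. This proves $(\star)_{a+1}$.

By $(\star)_N$, we have $E_\FF\in\F_N(\FF)$. Since $\FF$ has no non-trivial $p'$-extension, $E_\FF$ is trivial.\qed

\subsection{Proof of the second main theorem}

The sufficiency of the stated conditions is contained in the main theorem. For their necessity, we construct rational bundles on $X_{\ol K}$ which are non-trivial over $\FF$. Set $L:=\ol K(X)$. For a point $y$ of codimension one in $X_{\ol K}$, let $\Oh_y$ be its local ring, $\widehat\Oh_y=\ell_y[[u]]$ the completion, and $L_y:=\ell_y((u))$.

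A torsor over $L$ which extends to all the rings $\Oh_y$ comes from a rational bundle. Indeed, one glues a model on a dense open subset to models near the finitely many missing points $y$. Moreover, a torsor extends to $\Oh_y$ if it is trivial over $L_y$. To see this, represent it by $h\in\HH^0(L)$. A $\GL_r(L_y)$-translate of $h$ lies in $\HH^0(\widehat\Oh_y)$. Since $\GL_r(L_y)=\GL_r(L)\cdot\GL_r(\widehat\Oh_y)$, a $\GL_r(L)$-translate lies in $\HH^0(\widehat\Oh_y)\cap\HH^0(L)=\HH^0(\Oh_y)$.

Suppose $d^{j-1,2}\ne0$. Theorem \ref{Rigid}, ii), provides a class
$$
\alpha:=\{t^{-1}\omega\}\in H_p^{j+1}(L)\quad\hbox{with}\quad\alpha_\FF\ne0 .
$$
Locally on $X$, $\omega$ lifts to a regular form. So, $\alpha$ comes from $H_p^{j+1}(\Oh_y)$ for every $y$. By Lemma \ref{Purity}, i),
\begin{equation}\label{Local}
H^{j+1}_p(\ell_y)=0\quad\Longrightarrow\quad\alpha_{L_y}=0 .
\end{equation}

Ad i). Assume $d^{0,2}\neq0$, and take $j=1$. At a point $y$, we may represent $\alpha$ by $\sum_{i=1}^na_i\,db_i/b_i$ with $a_i\in\Oh_y$ and $b_i\in\Oh_y^\times$. Then, $\bigotimes_i[a_i,b_i)$ is an Azumaya algebra of degree $p^n$ over $\Oh_y$. Its generic fiber is the central simple algebra of degree $p^n$ with class $\alpha$, which does not depend on $y$. We obtain a rational $\PGL_{p^n}$-bundle which is non-trivial over $\FF$.

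Ad ii). Assume that $n=2$, that $d^{0,2}\ne0$, and that $p$ divides the order of $\pi_1(G)$. Choose a subgroup $\mu_p\subseteq\pi_1(G)$. In terms of the simple coroots of $G^{\rm sc}$, its embedding is given by $\sum c_i\beta_i^\vee$ with $c_i\in\Z/p$. As it is central,
$$
\sum_ic_i\langle\beta_l,\beta_i^\vee\rangle=0\quad\hbox{in }\Z/p,\ \hbox{for all }l .
$$
Let $J$ be a connected component of the subdiagram $\{\,i\,|\,c_i\ne0\,\}$. We check that it has type $A_{p-1}$ (compare \cite{BFM} for compact groups). The equations with $l\in J$ involve only the $c_i$ with $i\in J$. Let $p=2$. A connected diagram of rank at least two has an end $l$ whose neighbor $i$ satisfies $\langle\beta_l,\beta_i^\vee\rangle=-1$. This would force $c_i=0$, so that $J$ has rank one. Let $p$ be odd. Since $p$ divides the Cartan determinant of $J$, the type is $A_m$ with $p\,|\,m+1$, or it is $E_6$ and $p=3$. Starting from an end, and up to the branch point, the coefficients are $c,2c,3c,\dots$ None of them is zero. This excludes $E_6$ and gives $m=p-1$.

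Thus, the derived group of a Levi subgroup of $G^{\rm sc}$ has the form $(\SL_p)^s$ and contains our $\mu_p$ via $\zeta\mapsto(\zeta^{a_1},\dots,\zeta^{a_s})$, with all $a_i$ prime to $p$. The group $H:=(\SL_p)^s/\mu_p$ maps to $G$ and is a central extension of $(\PGL_p)^s$ by $(\mu_p)^s/\mu_p$.

Over the function field of a surface over an algebraically closed field, the period of a Brauer class equals its index, also if it is divisible by $p$ (\cite{dJS}, \cite{Li}). Hence, $a_i\alpha$ is the class of a $\PGL_p$-torsor over $L$, for each $i$. In flat cohomology, the tuple $(a_1\alpha,\dots,a_s\alpha)$ comes from $\alpha\in H^2(L,\mu_p)$, so that it vanishes in $H^2(L,(\mu_p)^s/\mu_p)$. The tuple of torsors therefore lifts to an $H$-torsor $E$, and the obstruction to lifting $E$ to $(\SL_p)^s$ is $\alpha$.

By Tsen's theorem and \eqref{Local}, $\alpha_{L_y}=0$ for all $y$. So, $E_{L_y}$ lifts to $(\SL_p)^s$ and is trivial. The induced $G$-torsor thus comes from a rational $G$-bundle. The obstruction to lifting it to $G^{\rm sc}$ is the image of $\alpha$ in $H^2(L,\pi_1(G))$. A character of $\pi_1(G)$ which extends $\mu_p\subset\mathbb G_m$ maps this obstruction back to $\alpha\in\Br(L)$. Since $\alpha_\FF\ne0$, the bundle is non-trivial over $\FF$.

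Ad iii). Let $p=2$, and let $X$ be a threefold which is not Hodge--Witt. By Facts \ref{Domino} and Part i), we may assume $d^{1,2}\neq0$, and we take $j=2$. By Kato's theorem \cite{K2}, $\alpha\in H_2^3(L)\cong I_q^3(L)/I_q^4(L)$ is the class of a non-zero anisotropic quadratic form in $I^3_q(L)$. As $L$ is a $C_3$-field, this form has dimension at most eight. So, it is similar to a threefold Pfister form (\cite{EKM}, \S\S 23 and 25). The latter is the norm form of an octonion algebra, which splits over an extension of $L$ if and only if $\alpha$ vanishes there.

The fields $\ell_y$ are $C_2$-fields. All threefold Pfister forms over them are therefore hyperbolic, and $H_2^3(\ell_y)=0$. By \eqref{Local}, the $G_2$-torsor of our octonion algebra is trivial over every $L_y$. It comes from a rational $G_2$-bundle which is non-trivial over $\FF$. Hence, $(X,G_2)$ does not have projective moduli.\qed

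\end{document}
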